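\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
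\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Synthetic Ricci flows through singularities]{Regularity and uniqueness of synthetic Ricci flows through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study time-dependent metric measure spaces whose heat flow satisfies the gradient estimates of a super-Ricci flow and Perelman's entropy monotonicity, and whose heat kernels have, on average, the Euclidean entropy to better than first order. No smooth structure or Ricci bound is assumed, and the topology may change. We prove a regularity theorem of Brakke type in every dimension: such a flow is a smooth Ricci flow near each point where the entropy is almost Euclidean, and hence outside a closed null set. In dimension three, above an explicit order of approximation, the flow from a closed orientable manifold exists for all time and is unique. It is the Ricci flow through singularities of Perelman, Kleiner--Lott and Bamler--Kleiner.
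\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to show that Ricci flow, including its passage through singularities, can be recognised from a heat flow on a family of metric measure spaces.

Solutions of $\partial_tg=-2\Ric$ usually become singular in finite time. In dimension three, Kleiner and Lott \cite{KL17} obtained a flow through the singularities as a limit of Perelman's flows with surgery \cite{P02,P03}. Bamler and Kleiner \cite{BK22} proved that it is unique among smooth spacetimes with canonical neighbourhoods. In all dimensions, Bamler \cite{Bam20a,Bam23,Bam20b} proved that non-collapsed limits of smooth flows are smooth outside a small set. Choi and Haslhofer \cite{CH} showed that these limits satisfy the path space inequalities of \cite{HN18}. All these theories start from smooth objects. Mean curvature flow, in contrast, has a notion of weak solution which presupposes no smoothness, together with a theorem that recovers it \cite{Bra78}.

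Optimal transport suggests such a notion for Ricci flow. McCann and Topping \cite{MT10}, Sturm \cite{Stu18}, and Kopfer and Sturm \cite{KS18,KS21} expressed the inequality $\partial_tg\ge-2\Ric$ through the heat flow and the entropy. Erbar, Li and Schultz \cite{ELS} added a reverse inequality, in the form of short-time asymptotics, and so defined \emph{weak} and \emph{rough} Ricci flows of metric measure spaces. They showed that these notions are correct for smooth flows. They also conjectured that, under a dimension bound, the reference measure is a multiple of the Hausdorff measure. Other reverse conditions have been proposed by Flaim, Hupp and Sturm \cite{FHS} and by Lakzian \cite{Lak}; see the survey \cite{Survey}.

The stated motivation of \cite{ELS} is to flow through singularities. However, the definitions there fix the topology, which rules out a neckpinch. They also reject many conical points \cite{ES21,ZLi}. We know of no synthetic notion for which regularity and uniqueness through singularities have been established. We obtain one by changing the scheme of \cite{ELS} in two ways. The uniform Ricci bound on the time slices is replaced by Perelman's monotonicity, and the reverse inequality is imposed only on average.

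\subsection{Setting and main results}

Fix an integer $n\ge2$ and $T<\infty$. For $t\in[0,T)$ let $(X_t,d_t)$ be an at most countable, possibly empty, union of complete separable length spaces at infinite distance from each other. Let $\m_t$ be a finite Borel measure on $X_t$ with full support. The slices are related only by Markov kernels $\nu_{x;s}\in\mathcal P(X_s)$, for $x\in X_t$ and $s\le t$. These satisfy $\nu_{x;t}=\delta_x$ and the Chapman--Kolmogorov equation.

We write $\X=\bigsqcup_tX_t$, with time function $\ft$. We put $P_{t,s}f(x)=\int f\d\nu_{x;s}$ and denote the dual action on measures by $\hat P_{t,s}$. Further, $|\nabla f|$ is the local Lipschitz constant and $\ent_t$ is the Boltzmann entropy relative to $\m_t$. The \emph{Nash entropy} of $x\in X_t$ is
\[
\N_\tau(x)=-\ent_{t-\tau}(\nu_{x;t-\tau})-\tfrac n2\log(4\pi e\tau),\qquad0<\tau<t .
\]
It vanishes on Euclidean space.

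\begin{definition}\label{def:main}
Let $p>1$. We call $\X$ a \emph{synthetic Ricci flow} of dimension $n$ and order $p$ if the following conditions hold for some constants $H,Y,K\ge0$.
\begin{enumerate}
\item[(\emph{super})] For $s<t$, the operator $P=P_{t,s}$ maps bounded Borel functions to Lipschitz functions. For bounded Lipschitz $f$,
\[
|\nabla Pf|\le P|\nabla f|,\qquad |\nabla Pf|^2\le\frac{Pf^2-(Pf)^2}{2(t-s)}\le P|\nabla f|^2 .
\]
Moreover $\iint d_s^2\d\nu_{x;s}\d\nu_{x;s}\le H(t-s)$ for all $x\in X_t$.
\item[(\emph{ent})] For every $\mu\in\mathcal P(X_t)$, the function $s\mapsto\exp\big(-\frac2n\ent_s(\hat P_{t,s}\mu)\big)$ is concave on $(0,t)$. Moreover $-Y\le\N\le0$.
\item[(\emph{vol})] $\hat P_{t,s}\m_t\le e^{K(t-s)}\m_s$, and $t\mapsto\m_t(X_t)$ is continuous.
\item[(\emph{sub})] For every compact interval $J\subset(0,T)$,
\[
\int_J\int_{X_t}|\N_\tau|\d\m_t\d t=O(\tau^p)\qquad\text{as }\tau\to0 .
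\]
\end{enumerate}
\end{definition}

The gradient estimates in (\emph{super}) are standard characterisations of super-Ricci flows \cite{KS21,HN18}. They are dual to the Wasserstein contraction used in \cite{ELS}. The variance bound is Bamler's $H$-concentration \cite{Bam23}. Condition (\emph{ent}) is Perelman's monotonicity, written as concavity of the entropy power \cite{Cos85,LL}, together with non-collapsing. Condition (\emph{vol}) is a lower bound on scalar curvature, and it forbids the sudden loss of a component.

On a smooth family of metrics, $\N_\tau=-\frac\tau2\tr(\Ric+\frac12\partial_tg)+O(\tau^2)$. So (\emph{sub}) says that the trace of the Ricci flow excess of \cite{ELS} vanishes on average. The idea of detecting Ricci flows among super-Ricci flows by an integrated scalar quantity appears in \cite{FHS}.

We equip $\X$ with a parabolic distance $d^*$, defined in \eqref{eq:dstar}, whose balls we denote by $B^*$. We say that $\X$ is a \emph{smooth Ricci flow} on an open set if that set is a Ricci flow spacetime on which $d_t$ is locally the Riemannian distance, $\m_t$ is the Riemannian volume, and all functions $P_{t,s}f$ are smooth solutions of the heat equation. The \emph{regular set} is
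\[
\Reg=\{x\in\X:\ \ft(x)>0,\ \N_\tau(x)\to0\text{ as }\tau\to0\}.
\]

\begin{theorem}[Local regularity]\label{thm:reg}
There is $\eps=\eps(n,p,H,Y)>0$ with the following property. Let $\X$ be a synthetic Ricci flow, $x\in X_t$ and $2r^2<\min\{t,T-t\}$. Suppose that
\[
\N_{r^2}(x)\ge-\eps .
\]
Then $B^*(x,\eps r)$ lies in an open set $U\subset\Reg$ on which $\X$ is a smooth Ricci flow.

More precisely, there is a bi-Lipschitz chart from $U$ onto a Euclidean parabolic cylinder of radius comparable to $r$. In this chart $g$ and $g^{-1}$ satisfy scale-invariant $C^k$ bounds for all $k$. The constants depend only on $k,n,p,H,Y$.
\end{theorem}

For flows which are already smooth, the curvature bound is the $\eps$-regularity theorem of Hein--Naber \cite{HN14} and Bamler \cite{Bam20a}. Their proofs blow up at the curvature scale. In our setting no such scale exists beforehand, and not a single point is assumed to be smooth.

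\begin{corollary}[Partial regularity]\label{cor:partial}
Let $\X$ be a synthetic Ricci flow of order $p$.
\begin{enumerate}[(i)]
\item The set $\Reg$ is open and $\X$ is a smooth Ricci flow on $\Reg$. For $x\in\Reg$, the measures $\nu_{x;s}$ are given by the minimal heat kernel of $\Reg$.
\item For every $t>0$ we have $\m_t(X_t\setminus\Reg)=0$. Thus $\m_t$ is the Hausdorff measure $\mathcal H^n$ on $\Reg\cap X_t$.
\item On compact subintervals of $(0,T)$, the points of regularity scale at most $r$ have space-time measure $O(r^{2p})$.
\item If $p>n/2$, then outside a closed null set of times $\X$ is a smooth Ricci flow of closed manifolds.
\end{enumerate}
\end{corollary}

The regularity scale is defined in Section~\ref{sec:sing}. Part (ii) is the analogue, for our flows, of the conjecture in \cite{ELS}. Our second main result is that the three-dimensional problem has exactly one solution.

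\begin{theorem}[Existence and uniqueness in dimension three]\label{thm:3d}
Let $(M,g)$ be a closed orientable Riemannian $3$-manifold, let $\M$ be its singular Ricci flow in the sense of \cite{KL17}, and let $T>0$ be arbitrary.
\begin{enumerate}[(i)]
\item The metric completions of the slices $\M_t$, $t<T$, with their volume measures and the heat kernel, form a synthetic Ricci flow of every order $p\in(1,2)$.
\item Let $\X$ be a three-dimensional synthetic Ricci flow of order $p>3/2$. Suppose that it agrees with the classical flow of $(M,g)$ on some interval $[0,t_0]$, $t_0>0$. Then $X_0\cup\Reg$ is isomorphic to $\M_{[0,T)}$ as a Ricci flow spacetime.
\end{enumerate}
\end{theorem}

By Corollary~\ref{cor:partial}, the isomorphism preserves measures and heat kernels. It is defined almost everywhere on each slice, and everywhere on almost every slice. In particular, curvature pinching and canonical neighbourhoods, which are part of the definition in \cite{KL17}, are consequences of Definition~\ref{def:main}.

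Some questions are left open. We do not prove existence beyond the first singular time for $n\ge4$, where uniqueness is not expected \cite{AK22,Non}. We do not know whether $O(\tau^p)$ can be replaced by $o(\tau)$ in Theorem~\ref{thm:reg}. Finally, our theorems concern Definition~\ref{def:main}. We do not claim that it includes all weak or rough Ricci flows of \cite{ELS}.

\subsection{Examples}

\emph{Smooth flows.} Ricci flows of closed manifolds are synthetic Ricci flows of order $2$, by \cite{P02,HN14,Bam20a}. The static round sphere satisfies all four conditions with $p=1$. So the assumption $p>1$ cannot be dropped.

\emph{Orbifolds.} The static flat orbifold $\mathbb T^n/\{\pm1\}$ inherits (\emph{super}), (\emph{ent}) and (\emph{vol}) from the torus. At distance $d$ from the singular points, $|\N_\tau|\le Ce^{-d^2/C\tau}$. Hence for $n\ge3$ it is a synthetic Ricci flow of order $n/2$. This shows that the exponent in (iii) and the threshold in (iv) of Corollary~\ref{cor:partial} cannot be improved in general.

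\subsection{Heuristics}

Let $u^1,\dots,u^n$ solve the heat equation on a smooth super-Ricci flow. Put $G^{ij}=\langle\nabla u^i,\nabla u^j\rangle$ and $E=\Ric+\frac12\partial_tg\ge0$. Bochner's formula reads
\[
(\Delta-\partial_t)G^{ij}=2\langle\nabla^2u^i,\nabla^2u^j\rangle+2E(\nabla u^i,\nabla u^j).
\]
The integral of the right-hand side can be read off from the variances of $u$, so it makes sense on $\X$. Minimising it over $u$ at time scale $\tau$ gives a \emph{splitting defect} $\D_\tau$. The mutual information along the heat flow shows that $\D_\tau$ is bounded on average by $|\N_{2\tau}|$.

If the $u^i$ are coordinates, the Hessian term is quadratic in $\nabla G$. So where the flow is almost Euclidean, a defect at one scale must come from a much larger or a much smaller scale (Proposition~\ref{prop:three}). Condition (\emph{sub}) says that nothing comes from infinitely small scales. This turns the averaged hypothesis into pointwise decay, and smoothness follows. Splitting maps and harmonic coordinates are used in the spirit of \cite{And90,CJN21,Bam20b}.

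In dimension three the main difficulty is to exclude flat cones as blow-up limits. If $e^{-f}\vol$ is a heat kernel measure, then $\int|\Rm|^2e^{-f}$ is bounded. In this dimension the conformal metric $e^{2f}g$ then has an \emph{unweighted} $L^2$ bound on its curvature. Such a bound is subcritical, so the limits are smooth.

\medskip
\noindent\textbf{Plan of the paper.}
Section~\ref{sec:prelim} develops the calculus of heat flows and quotes results on singular Ricci flows. Section~\ref{sec:defect} studies the splitting defect. Theorem~\ref{thm:reg} and Corollary~\ref{cor:partial} are proved in Section~\ref{sec:reg}. The two parts of Theorem~\ref{thm:3d} are proved in Sections~\ref{sec:unique} and~\ref{sec:exist}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

For a function $f$ on $\X$ and $x\in X_t$ we write
\[
P_\tau f(x)=\int f\d\nu_{x;t-\tau},\qquad\|f\|_{q,\tau}=\big(P_\tau|f|^q(x)\big)^{1/q}.
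\]
We call $\tau$ the \emph{backward time}. The Markov process from $x$ with transition kernels $\nu$ is denoted by $Z_\tau\in X_{t-\tau}$.

A \emph{heat flow} is a function $u=P_{\cdot,s}f$ with $f$ bounded and Borel, possibly vector valued. Thus $P_\tau u=u$. We put $\Cov_\tau u=P_\tau(u\otimes u)-u\otimes u$ and $\Var_\tau u=\tr\Cov_\tau u$. Then
\begin{equation}\label{eq:add}
\Cov_{\tau+\sigma}u=\Cov_\tau u+P_\tau\Cov_\sigma u .
\end{equation}
Since the slices are length spaces, (\emph{super}) gives, for scalar $f$,
\begin{equation}\label{eq:lip}
\Lip P_{t,s}f\le\min\big\{\Lip f,\ \|f\|_\infty/\sqrt{2(t-s)}\big\}.
\end{equation}
In particular $\hat P_{t,s}$ does not increase the Wasserstein distance $W_1$.

Time integrals of functions not known to be measurable are upper integrals. We use parabolic rescaling freely. It preserves $\N$, $H$ and $Y$.

\subsection{Calculus of heat flows}

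The following lemma adapts standard semigroup arguments \cite{BGL14,HN14}.

\begin{lemma}\label{lem:calc}
Let $u$ be a heat flow, and consider points later than its initial time.
\begin{enumerate}[(i)]
\item The limit $\Gamma(u)=\lim_{\tau\to0}\Cov_\tau u/2\tau$ exists at every point. The matrix $P_\tau\Gamma(u)$ is nondecreasing and right-continuous in $\tau\ge0$, and $\Cov_\tau u=2\int_0^\tau P_\sigma\Gamma(u)\d\sigma$. For scalar $u$,
\[
|\nabla u|\le\Gamma(u)^{1/2}\le P_\tau|\nabla u|\le P_\tau\big(\Gamma(u)^{1/2}\big).
\]
\item For Lipschitz $f$ and $q<\infty$ we have $\|f-P_\tau f(x)\|_{q,\tau}\le C_q\sqrt\tau\Lip f$. For $\phi\in C^3$,
\[
P_\tau\phi(u)-\phi(u)=\int_0^\tau P_\sigma\big(\partial_{ij}\phi(u)\,\Gamma(u)^{ij}\big)\d\sigma .
\]
\item If $a<b$, $1<q<q'$ and $(q'-1)a\le(q-1)b$, then $\|u\|_{q',a}\le\|u\|_{q,b}$.
\item Let $\mu,\mu'\in\mathcal P(X_t)$ satisfy $W_1(\mu,\mu')\le A\sqrt{t-s}$. Then $\hat P_{t,s}\mu'$ is absolutely continuous with respect to $\hat P_{t,s}\mu$, with a modulus that depends only on $A$.
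\end{enumerate}
\end{lemma}

\begin{proof}
(i) By polarisation we may assume that $u$ is scalar. By \eqref{eq:add} and (\emph{super}),
\[
2\sigma P_\tau|\nabla u|^2\le\Var_{\tau+\sigma}u-\Var_\tau u\le2\sigma P_{\tau+\sigma}|\nabla u|^2 .
\]
So $\Var_\tau u$ is convex in $\tau$, and by \eqref{eq:add} its right derivative is $2P_\tau\Gamma(u)$. It is continuous up to the initial time of $u$, because Lipschitz functions are dense in $L^2$. Finally,
\[
|\nabla u|^2\le\Gamma(u)\le P_\sigma\big(P_{\tau-\sigma}|\nabla u|\big)^2\longrightarrow(P_\tau|\nabla u|)^2\qquad(\sigma\to0).
\]

(ii) The Poincar\'e inequality gives exponential concentration of Lipschitz functions, hence the moment bound. Taylor's formula then gives $P_\sigma\phi(u)-\phi(u)=\frac12\partial_{ij}\phi(u)(\Cov_\sigma u)^{ij}+O(\sigma^{3/2})$. This implies the chain rule.

(iii) Let $u$ be positive, bounded away from zero, with Lipschitz initial datum. By (i) and the Cauchy--Schwarz inequality, $P_\sigma(\Gamma(u)/u)$ is nondecreasing in $\sigma$. So (ii) gives
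\begin{equation}\label{eq:lsi}
\tau\,\frac{|\nabla u|^2}u\le P_\tau(u\log u)-u\log u\le\tau P_\tau\frac{|\nabla u|^2}u .
\end{equation}
The upper bound is a logarithmic Sobolev inequality. Gross's computation, with the chain rule (ii), shows that $\|u\|_{q(\tau),\tau}$ is nondecreasing when $(q(\tau)-1)\tau$ is constant.

(iv) For $0<u<1$, the lower bound in \eqref{eq:lsi} says that $\sqrt{\log(1/u)}$ is $(4\tau)^{-1/2}$-Lipschitz. Apply this to approximations of $u=P_{t,s}1_B$ and couple $\mu$ with $\mu'$.
\end{proof}

We write $\Gamma(u,v)$ and $\Cov_\tau(u,v)$ for the associated bilinear forms.

\subsection{Distance, information and volume}

In analogy with the parabolic neighbourhoods of \cite{Bam20a}, we put
\begin{equation}\label{eq:dstar}
\begin{aligned}
d^*(x,y)=\inf\big\{r:\ &|\ft(x)-\ft(y)|\le r^2\text{ and }W_1(\nu_{x;s},\nu_{y;s})\le r\\
&\text{for }s=(\max\{\ft(x),\ft(y)\}-r^2)_+\big\}.
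\end{aligned}
\end{equation}
By the contraction of $W_1$, this is a pseudodistance, and $d^*\le d_t$ on $X_t$. By \eqref{eq:lip}, heat flows are locally $d^*$-Lipschitz after their initial time. Lemma~\ref{lem:calc}(ii) and the variance bound give
\begin{equation}\label{eq:mom}
\|d^*(x,\cdot)\|_{q,\tau}\le C(q,H)\sqrt\tau .
\end{equation}

By (\emph{ent}), the positive function $\tau\exp(\frac2n\N_\tau(x))$ is concave. Hence $\N_\tau(x)$ is continuous and nonincreasing in $\tau$, and $\tau\N_\tau(x)$ is concave. For $0<a<b$ let $I_x(a,b)$ be the mutual information of $Z_a$ and $Z_b$. This is the relative entropy of their joint law with respect to the product of their laws. The definition of $\N$ gives
\begin{equation}\label{eq:info}
I_x(a,b)=\frac n2\log\frac b{b-a}+\N_b(x)-P_a\N_{b-a}(x).
\end{equation}

Condition (\emph{vol}) ensures that every point has a future.

\begin{lemma}\label{lem:future}
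For $T'<T$ and $v>0$ there are $\delta,C>0$ such that the following holds. If $s\le T'$, $\m_s(B(z,r))\ge v$ and $0<t-s<\delta$, then there is $y\in X_t$ with $W_1(\nu_{y;s},\delta_z)\le r+C\sqrt{t-s}$.
\end{lemma}

\begin{proof}
For small $\delta$, the nonnegative measure $e^{K(t-s)}\m_s-\hat P_{t,s}\m_t$ has mass less than $v/2$. So some $y$ satisfies $\nu_{y;s}(B(z,r))\ge v/(2\m_t(X_t))$. Now use the variance bound.
\end{proof}

\subsection{Singular Ricci flows}

A \emph{Ricci flow spacetime} is a manifold with a time function $\ft$, a vector field $\partial_\ft$ with $\partial_\ft\ft=1$, and metrics $g_t$ on the slices such that $\mathcal L_{\partial_\ft}g=-2\Ric$. We write $\Box=\partial_\ft-\Delta$, and $R$ is the scalar curvature. The spacetime is \emph{$0$-complete} if spatial curves of finite length and trajectories of $\pm\partial_\ft$ have endpoints, within the time interval considered, whenever the curvature is bounded along them.

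A \emph{$\kappa$-solution} is a complete, non-flat, $\kappa$-non-collapsed ancient flow with bounded nonnegative curvature. A point is \emph{$\delta$-canonical} if, after rescaling to $R=1$, a backward parabolic neighbourhood of size $\delta^{-1}$ is $\delta$-close in $C^{[1/\delta]}$ to one in a $\kappa$-solution. We use the following two results.

\begin{theorem}[Kleiner--Lott \cite{KL17,KL20}]\label{thm:KL}
Every closed orientable $3$-manifold $(M,g)$ is the initial slice of a $0$-complete Ricci flow spacetime $\M$. On each $\M_{[0,T]}$ the following hold.
\begin{enumerate}[(i)]
\item The function $R$ is proper and bounded below. Let $\bar R=R+\mathrm{const}\ge1$. The flow has uniformly bounded geometry at scale $\bar R^{-1/2}$ on backward parabolic neighbourhoods.
\item There is $\kappa>0$ such that, for every $\delta$, all points of large enough curvature are $\delta$-canonical.
\item The volume of $\M_t$ is finite and continuous in $t$, and $\bar R$ is integrable over space-time. Almost every slice is compact.
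\end{enumerate}
\end{theorem}

\begin{theorem}[Bamler--Kleiner {\cite[Theorem 1.3]{BK22}}]\label{thm:BK}
There is $\delta_0>0$ with the following property. Consider two orientable $0$-complete three-dimensional Ricci flow spacetimes over $[0,T]$, in which all points of large enough curvature are $\delta_0$-canonical. Then any isometry of their initial slices extends uniquely to an isomorphism of the spacetimes.
\end{theorem}

\section{The splitting defect}\label{sec:defect}

This section uses only (\emph{super}) and the bounds on $\N$. Constants depend only on $n$ and on the indicated parameters. Constants such as $C_\tau$ are locally bounded in those parameters.

\subsection{Energy of a heat flow}

For a heat flow $u$ with values in $\R^l$, $l\le n+1$, we define
\begin{equation}\label{eq:e}
e_u(x,\tau)=\frac{\Var_\tau u-2\Var_{\tau/2}u}\tau(x)=\int_0^\tau2\min\Big\{\frac\sigma\tau,1-\frac\sigma\tau\Big\}\,\mathrm d_\sigma\big[P_\sigma\tr\Gamma(u)(x)\big].
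\end{equation}
This is a nonnegative quadratic form in $u$. Comparing the tent functions in the integrand gives, for $\theta\le1$ and even $k$,
\begin{equation}\label{eq:tent}
e_u(x,\theta\tau)\le\theta^{-1}e_u(x,\tau),\qquad e_u(x,k\sigma)\le\sum_{j=0}^{k-2}P_{j\sigma}e_u(\cdot,2\sigma)(x).
\end{equation}
Also, $\Cov_\tau u/2\tau$ is nondecreasing in $\tau$, and its trace drops by $e_u(x,\tau)/2$ when $\tau$ is halved.

\begin{definition}
A heat flow $u$ is \emph{normalised} at $(x,\tau)$ if $u(x)=0$ and $\Cov_\tau u(x)=2\tau I$. The \emph{splitting defect} is
\[
\D_\tau(x)=\min\big\{1,\ \inf e_u(x,\tau)\big\},
\]
where the infimum is over $\R^n$-valued heat flows normalised at $(x,\tau)$.

A \emph{splitting sequence} consists of flows $\X_k$, points $x_k$ and $\R^l$-valued heat flows $w_k$ normalised at $(x_k,1)$, such that $e_{w_k}(x_k,1)\to0$.
\end{definition}

The function $\D_\tau$ is upper semicontinuous on each slice. By the remarks above, $\D_{\theta\tau}\le C_\theta\D_\tau$. We denote by $\gamma_\tau$ the centred Gaussian measure with covariance $2\tau I$.

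\begin{lemma}\label{lem:split}
Let $w$ be normalised at $(x,1)$ and $e=e_w(x,1)\le1$. Then
\begin{align*}
&\|\Gamma(w)-I\|_{1,\tau}\le C_\tau\sqrt e,\quad\|P_\sigma\Gamma(w)-\Gamma(w)\|_{1,\tau}\le C_{\tau,\sigma}\,e&&(0<\tau\le\tau+\sigma<1),\\
&\|\Gamma(w)-I\|_{2,\tau}\le C_\tau\sqrt e&&(0<\tau\le1/4).
\end{align*}
Along a splitting sequence, the finite-dimensional distributions of $(w_k(Z_\tau))_{\tau\le1}$ converge to those of Brownian motion with generator $\Delta$.
\end{lemma}

\begin{proof}
By polarisation it suffices to prove the estimates for scalar $w$. The nondecreasing function $g(\tau)=P_\tau\Gamma(w)(x)$ has mean $1$ on $[0,1]$. So $|g(\tau)-1|\le C_\tau e$ by \eqref{eq:e}. Since $P_\sigma\Gamma\ge\Gamma$, this proves the second estimate.

Let $f=\Gamma(w)^{1/2}$, and let $v$ be the heat flow starting from $f$ at backward time $\tau$. Then $v\ge f$ by Lemma~\ref{lem:calc}(i). By convexity of the variance and \eqref{eq:add},
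\[
\Var_\tau v(x)\le2P_{\tau/2}\Var_{\tau/2}v(x)\le2\big(g(\tau)-g(\tau/2)\big).
\]
Hence $\|f-1\|_{2,\tau}\le C_\tau\sqrt e$, which gives the first estimate. Next, $(f-1)_+\le P_\sigma(f-1)_+$. So Lemma~\ref{lem:calc}(iii), applied from backward time $3/4$, gives $\|(f-1)_+\|_{4,\tau}\le C\sqrt e$ for $\tau\le1/4$. This proves the third estimate.

Along a splitting sequence, $\int_0^1\|\Gamma(w_k)-I\|_{1,\tau}\d\tau\to0$. By the chain rule, $P_\sigma e^{i\xi\cdot w_k}-e^{-\sigma|\xi|^2}e^{i\xi\cdot w_k}\to0$ in $\|\cdot\|_{1,\tau}$ whenever $\tau+\sigma\le1$. This is the convergence of the characteristic functions.
\end{proof}

\subsection{Entropy controls the defect}

\begin{lemma}\label{lem:dim}
The form $u\mapsto\Gamma(u)(x)$ has rank at most $n$ at every point. If $\mu\in\mathcal P(X_t)$, $0<a<b<t$ and $\tau\le b-a$, then
\begin{equation}\label{eq:avg}
\frac1b\int_0^a\!\!\int P_\sigma\D_\tau\d\mu\d\sigma\le C\int(P_a\N_{b-a}-\N_b)\d\mu\le C\int|\N_b|\d\mu .
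\end{equation}
In particular,
\begin{equation}\label{eq:Ibound}
0\le I_x(a,b)\le\frac n2\log\frac b{b-a},
\end{equation}
and there is no splitting sequence with $l=n+1$.
\end{lemma}

\begin{proof}
Mutual information is lower semicontinuous, and it does not increase under maps. So by Lemma~\ref{lem:split}, every splitting sequence satisfies
\begin{equation}\label{eq:Ilow}
\liminf_kI_{x_k}(a,b)\ge\frac l2\log\frac b{b-a}\qquad(0<a<b\le1).
\end{equation}
If the rank at $x$ exceeded $n$, blowing up at $x$ would give a splitting sequence with $l=n+1$. For $a$ close to $b$, this contradicts \eqref{eq:info} and $-Y\le\N\le0$.

Fix a point $y$ and a backward time $h$. The form $Q(f)=2h\,\Gamma(P_hf)(y)$ is bounded by the variance of $f$. It therefore extends to $L^2(\nu_{y;\ft(y)-h})$, with rank at most $n$ and eigenvalues in $[0,1]$. We claim that
\begin{equation}\label{eq:DQ}
\D_\tau(y)\le C(n-\tr Q)\qquad\text{for }\tau\le h .
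\end{equation}
We may assume $n-\tr Q\le\frac12$. Let $u$ start from the top $n$ eigenfunctions, normalised at $(y,h)$. Then $\Gamma(u)\le\Cov_\sigma u/2\sigma\le I$ at $y$ for all $\sigma\le h$, and $\tr\Gamma(u)=\tr Q$. Approximating by bounded functions and renormalising at $(y,\tau)$ gives \eqref{eq:DQ}.

Let $(A_i)$ be a finite Borel partition of $X_{t-b}$, and let $u_i$ be the heat flow from $1_{A_i}$. At a point $y\in X_{t-b+h}$, the functions $1_{A_i}/\sqrt{u_i(y)}$ with $u_i(y)>0$ are orthonormal. Hence $\sum_i\Gamma(u_i)/u_i\le\tr Q/2h$. The chain rule and \eqref{eq:DQ} give
\[
\int\sum_i\big[P_a(u_i\log u_i)-u_i\log u_i\big]\d\mu\le\frac n2\log\frac b{b-a}-\frac cb\int_0^a\!\!\int P_\sigma\D_\tau\d\mu\d\sigma .
\]
Along a refining and generating sequence of partitions, the left-hand side increases to $\int I_x(a,b)\d\mu$. With \eqref{eq:info} this proves \eqref{eq:avg} and \eqref{eq:Ibound}. The last assertion follows from \eqref{eq:Ibound} and \eqref{eq:Ilow}.
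\end{proof}

To change the base point we truncate. Let $u$ be normalised at $(y,1)$. Let $u^L$ be the heat flow which starts, at a backward time $b\le\frac12$, from the truncation of $u$ at height $L$. Lemma~\ref{lem:calc}(iii) gives $\|u\|_{3,b}\le C$. So for every point $y'$ and every time $s\ge\ft(y)-b$ before $y$ and $y'$, the covariance matrices satisfy
\begin{equation}\label{eq:trunc}
\big|\Cov_{\nu_{y';s}}(u^L)-\Cov_{\nu_{y;s}}(u)\big|\le C\big(L^{-1/2}+L^2\|\nu_{y';s}-\nu_{y;s}\|_{TV}\big).
\end{equation}

\begin{lemma}\label{lem:base}
For $\delta>0$ there is $a>0$ such that $\D_{\tau/2}\le CP_\sigma\D_\tau+\delta$ whenever $\sigma\le a\tau$. Consequently, for $\eps_1>0$ there is $\eps_2>0$ such that $\N_{4\tau}(x)\ge-\eps_2$ implies $\D_\tau(x)\le\eps_1$.
\end{lemma}

\begin{proof}
Let $\tau=1$ and $x\in X_t$. By \eqref{eq:Ibound}, $I_x(\sigma,\frac14)\le C\sigma$. The inequalities of Markov and Pinsker give $y\in X_{t-\sigma}$ with
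\[
\D_1(y)\le2P_\sigma\D_1(x),\qquad\|\nu_{y;s}-\nu_{x;s}\|_{TV}\le C\sqrt\sigma\quad\text{for }s\le t-\tfrac14 .
\]
We may assume that $\D_1(y)$ is small. Take $u$ almost optimal at $(y,1)$ and truncate it at time $t-\frac12$. Apply \eqref{eq:trunc} at $s=t-\frac12$ and $s=t-\frac14$, choosing first $L$ large and then $a$ small. This proves the first claim. The second follows from it and \eqref{eq:avg} with $\mu=\delta_x$.
\end{proof}

\subsection{Blow-up of heat flows}

Fix a splitting sequence with $l=n$. We write $f_k\to f$ \emph{at $\tau$} if $f$ is continuous on $\R^n$ and $(f_k-f\circ w_k)(Z_\tau)\to0$ in probability. A function $v(\xi,\tau)$ is \emph{caloric} if $v(\cdot,a)=e^{(b-a)\Delta}v(\cdot,b)$ for $a<b$. The next lemma shows that $w_k$ carries all the information about the process.

\begin{lemma}\label{lem:blow}
Let $v_k$ be heat flows with $\|v_k\|_{q,b}\le C$, where $q>1$ and $b\le1$. Pass to a subsequence such that $P_b(v_k\,\phi(w_k))(x_k)\to\int f\phi\d\gamma_b$ for all $\phi\in C_c(\R^n)$, where $f\in L^q(\gamma_b)$. Let $v$ be the caloric extension of $f$. Then $v_k\to v$ at every $a\in(0,b)$. If $q=2$, then also $\Var_av_k(x_k)\to\Var_{\gamma_a}v$, and $\Gamma(v_k,w_k^i)\to\partial_iv$ at $a$.
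\end{lemma}

\begin{proof}
For the first claim we may truncate and assume $|v_k|\le1$. Let $\delta>0$. Choose a finite partition of $\R^n$ into rectangles such that the cells occupied by Brownian motion at times $a$ and $b$ have mutual information greater than $\frac n2\log\frac b{b-a}-\delta$. Pull the partition back by $w_k$.

Let $\pi_k$ be the law of $(Z_a,Z_b)$. Let $\pi_k'$ give the same mass as $\pi_k$ to each product of cells, and be proportional there to the product of the marginals. The relative entropy of $\pi_k$ with respect to $\pi_k'$ equals $I_{x_k}(a,b)$ minus the mutual information of the cells. For large $k$ it is less than $\delta$, by \eqref{eq:Ibound} and Lemma~\ref{lem:split}.

By Pinsker's inequality, $v_k(Z_a)=\mathbb E[v_k(Z_b)\,|\,Z_a]$ is within $C\sqrt\delta$ in $L^1$ of the same conditional expectation under $\pi_k'$. The latter is a step function of $w_k(Z_a)$. Its values converge to those of the corresponding step function for $f$ and Brownian motion. That function is within $C\sqrt\delta$ of $v(\cdot,a)$ in $L^1(\gamma_a)$, for the same reason. So $v_k\to v$ at $a$.

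Let $q=2$. By Lemma~\ref{lem:calc}(iii), the variables $v_k^2(Z_a)$ are uniformly integrable. So the variances converge. Fix $\sigma\in(0,b-a)$. The quadratic form $\Cov_\sigma/2\sigma-\Gamma$ is pointwise nonnegative. Its $\|\cdot\|_{1,a}$-norm is bounded on $v_k$, and tends to zero on $w_k$ by Lemma~\ref{lem:split}. By the Cauchy--Schwarz inequality,
\[
\big\|\Gamma(v_k,w_k^i)-\Cov_\sigma(v_k,w_k^i)/2\sigma\big\|_{1,a}\to0 .
\]
Now apply the first claim to the heat flow starting from $v_kw_k^i$ at backward time $a+\sigma$. It gives $\Cov_\sigma(v_k,w_k^i)\to e^{\sigma\Delta}(\xi^iv)-\xi^ie^{\sigma\Delta}v=2\sigma\,\partial_iv(\cdot,a)$.
\end{proof}

\begin{lemma}\label{lem:korn}
There is $C$ such that for all $\theta,\delta\in(0,\frac12)$ there is $\eps_0>0$ with the following property. If $u$ is an $\R^n$-valued heat flow with $|\frac12\Cov_1u(x)-I|+e_u(x,1)\le\eps_0$, then
\begin{align}
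e_u(x,\theta)&\le C\theta\,e_u(x,1)+C\theta^{-1}\D_1(x),\label{eq:decay}\\
e_u(x,\tfrac18)&\le C\inf_{A\in\R^{n\times n}}\|\Gamma(u)-A\|_{3/2,\,1/4}^2+C\D_1(x)+\delta\,e_u(x,1).\label{eq:korn}
\end{align}
\end{lemma}

\begin{proof}
Consider a sequence with $\eps_0\to0$ and $\lambda=e_u(x,1)>0$, and omit its index. It suffices to prove both inequalities along a subsequence, up to errors $o(\lambda)$.

Choose $w$ normalised at $(x,1)$ with $e_w(x,1)\le\D_1(x)+o(\lambda)\le C\lambda$. Write
\[
u=u(x)+Lw+\sqrt\lambda\,\tilde v,
\]
where $\tilde v$ is orthogonal to the constants and to $w$ at backward time $1$. Then $e_{\tilde v}(x,1)\le C$. It follows that $\|\tilde v\|_{2,1}\le C$ eventually, since otherwise a normalised component of $\tilde v$ and $w$ would form a splitting sequence with $l=n+1$. After rotating $w$ we may assume $L\to I$. Let $v$ be the caloric limit of $\tilde v$.

The Hermite expansion gives $\Var_{\gamma_\tau}v=\sum_{j\ge1}c_j\tau^j$ with $c_j\ge0$ and $\sum c_j\le C$. So the Euclidean energy satisfies $e_v(0,\theta)\le C\theta$. Since $e_u\le Ce_w+2\lambda e_{\tilde v}$, we obtain \eqref{eq:decay} from \eqref{eq:tent} and Lemma~\ref{lem:blow}.

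Put $S_{ij}=\partial_iv^j+\partial_jv^i$. Lemma~\ref{lem:blow} gives $\lambda^{-1/2}(\Gamma(u)-L\Gamma(w)L^T)\to S$ at $1/4$. Second derivatives of $v$ are linear combinations of first derivatives of $S$. Together with Gaussian hypercontractivity, this gives
\[
e_v(0,\tfrac18)\le C\int_0^{1/8}\!\!\int|\nabla S|^2\d\gamma_\tau\d\tau\le C\Var_{\gamma_{1/8}}S\le C\inf_A\|S-A\|^2_{L^{3/2}(\gamma_{1/4})}.
\]
Now \eqref{eq:korn} follows from Fatou's lemma and the bound $\|\Gamma(w)-I\|^2_{2,1/4}\le Ce_w(x,1)$.
\end{proof}

\subsection{An inequality between three scales}

It is essential that the constant in the next statement does not depend on $\theta$.

\begin{proposition}\label{prop:three}
There is $C_0=C_0(n)$ such that for every $\theta=2^{-m}\le\frac1{32}$ there is $\eps_1>0$ with the following property. If $\D_1(x)\le\eps_1$, then
\[
\D_\theta(x)\le C_0\sum_{0\le j<16/\theta}P_{j\theta^2/16}\D_{\theta^2}(x)+C_0\theta^2\D_1(x).
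\]
\end{proposition}

\begin{proof}
Fix $\theta$ and consider a sequence with $0<\lambda=\D_1(x)\to0$. It suffices to prove the inequality along a subsequence, up to $o(\lambda)$. Choose $w$ normalised at $(x,1)$ with $e_w(x,1)\le2\lambda$.

\emph{Step 1: normal coordinates.} By Lemma~\ref{lem:split}, the heat flow starting from $\lambda^{-1/2}(\Gamma(w)-I)$ at backward time $1/4$ is bounded in $L^2$. Let $h$ be its caloric limit. The second estimate of Lemma~\ref{lem:split} shows that $\lambda^{-1/2}(\Gamma(w)-I)\to h$ at $1/8$.

Let $v$ be an $\R^n$-valued caloric polynomial of degree two with
\[
2\partial_i\partial_jv^l=(\partial_ih_{jl}+\partial_jh_{il}-\partial_lh_{ij})(0,0)
\]
and with bounded coefficients. Then $\tilde h_{ij}=h_{ij}-\partial_iv^j-\partial_jv^i$ has no Hermite component of degree one. So $\Var_{\gamma_\tau}\tilde h\le C\tau^2$ for $\tau\le\frac18$.

Truncating $v(w,1)$ at slowly increasing heights gives heat flows $\tilde v$ with $\|\tilde v\|_{2,1}\le C$ and limit $v$. Put $u=w-\sqrt\lambda\,\tilde v$. Then $e_u(x,1)\le C\lambda$ and $\Cov_1u(x)=2I+O(\sqrt\lambda)$. By Lemma~\ref{lem:blow}, $\lambda^{-1/2}(\Gamma(u)-I)\to\tilde h$ at $1/8$.

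Let $Q$ be the heat flow starting from $\Gamma(u)$ at backward time $1/8$, and put $\Pi=|Q-\Gamma(u)|$. By Lemmas~\ref{lem:split} and~\ref{lem:blow},
\begin{equation}\label{eq:varQ}
\Var_{2\theta}Q(x)\le C\theta^2\lambda+o(\lambda).
\end{equation}
Moreover $\|\Pi\|_{1,\tau}\le C_\tau\lambda$ and $\|\Pi\|_{2,\tau}\le C_\tau\sqrt\lambda$. By interpolation,
\begin{equation}\label{eq:Pi}
\|\Pi\|^2_{q,\tau}=o(\lambda)\qquad\text{for }1\le q<2,\ 0<\tau\le\tfrac18 .
\end{equation}

\emph{Step 2: bad points are negligible.} Put $\sigma=\theta^2/16$ and
\[
\Theta(y)=\big|\Cov_{16\sigma}u(y)/32\sigma-I\big|+e_u(y,16\sigma).
\]
Fix $\delta>0$, and call $y$ \emph{bad} if $\Theta(y)$ exceeds the constant $\eps_0$ of Lemma~\ref{lem:korn}. Eventually $x$ is not bad.

Let $1\le j<16/\theta$. We claim that $\Theta^2(Z_{j\sigma})/\lambda$ is uniformly integrable. Put $A_r=\Cov_ru-2rI$, so that $\Theta\le C(|A_{8\sigma}|+|A_{16\sigma}|)/\sigma$. For small $r'$ we have $A_r=A_{r'}+P_{r'}A_{r-r'}$. By Lemma~\ref{lem:split}, the first term has $\|\cdot\|_{2,j\sigma}$-norm at most $C_\theta r'\sqrt\lambda$. By Lemma~\ref{lem:calc}(iii), the second is $O(\sqrt\lambda)$ in $\|\cdot\|_{q,j\sigma}$ for some $q>2$. This proves the claim.

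At bad points, $e_u(\cdot,2\sigma)\le8\Theta\le8\Theta^2/\eps_0$. Their probability tends to zero. So they contribute $o(\lambda)$ to $P_{j\sigma}e_u(\cdot,2\sigma)(x)$.

\emph{Step 3: summation.} At the other points we apply \eqref{eq:korn} at time scale $16\sigma$, with $A=Q(y)$. This gives
\[
e_u(\cdot,2\sigma)\le C\Var_{4\sigma}Q+C\big(P_{4\sigma}\Pi^{3/2}\big)^{4/3}+C\D_{\theta^2}+\delta\,e_u(\cdot,16\sigma).
\]
Apply $P_{j\sigma}$ at $x$ and sum over $j$. By \eqref{eq:add}, the first terms add up to at most $C\Var_{2\theta}Q(x)$. By Lemma~\ref{lem:calc}(iii), each of the second terms is at most $C\|\Pi\|^2_{q,(j+4)\sigma}$ for some $q<2$. This is $o(\lambda)$ by \eqref{eq:Pi}. By \eqref{eq:e}, the last terms add up to at most $C_\theta\delta\lambda$. With \eqref{eq:tent} and \eqref{eq:varQ} we obtain
\[
e_u(x,\theta)\le C\sum_jP_{j\sigma}\D_{\theta^2}(x)+\big(C\theta^2+C_\theta\delta+o(1)\big)\lambda .
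\]
Since $\Cov_\theta u(x)/2\theta\to I$, we have $\D_\theta(x)\le2e_u(x,\theta)$ eventually. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Regularity}\label{sec:reg}

In the proof of Theorem~\ref{thm:reg} we may assume $r=1$ and $p\le3/2$. Constants may now depend on $n,p,H,Y$.

\subsection{Decay of the defect}

\begin{proposition}\label{prop:decay}
For every $\eta>0$ there are $\eps,c,C>0$ such that $\N_1(x)\ge-\eps$ implies
\[
\N_{1/2}(y)\ge-\eta,\qquad\D_\tau(y)\le C\tau^p\qquad\text{for all }y\in B^*(x,c),\ \tau\le c .
\]
\end{proposition}

\begin{proof}
Choose $\theta$ such that $16\cdot4^pC_0\theta^{p-1}+C_0\theta^{2-p}\le\frac12$. Let $\eps_1$ be given by Proposition~\ref{prop:three}, and $\eps_2$ by Lemma~\ref{lem:base}. We may assume $\eta\le\eps_2$.

Let $t=\ft(x)$ and $N(y)=\N_{\ft(y)-t+1}(y)$. By \eqref{eq:info} and \eqref{eq:Ibound}, $|P_\sigma N-N|\le C\sigma$ near time $t$. So on $B^*(x,3c)$, the function $N$ differs by at most $Cc$ from the heat flow starting from $N$ at time $t-c$. By \eqref{eq:lip}, $|N-N(x)|\le C\sqrt c$ on this ball. For small $\eps$ and $c$, monotonicity of $\N$ gives $\N_{1/2}\ge-\eta$ there. Hence
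\begin{equation}\label{eq:flat}
\D_\tau\le\eps_1\quad\text{on }B^*(x,3c)\text{ for all }\tau\le\tfrac18 .
\end{equation}

Let $\tau$ range over the powers of $\theta$. For a family of functions $F_\tau$ put
\[
(\mathcal KF)_\tau=C_0\sum_{0\le j<16/\theta}P_{j\theta\tau/16}F_{\theta\tau}+C_0\theta^2F_{\tau/\theta}.
\]
Let $\psi=(2c-d^*(x,\cdot))_+$ and $B_\tau=\min\{1,(A\tau/\psi^2)^p\}$, where $A$ is large.

Consider a point $y$ with $B_\tau(y)<1$. By \eqref{eq:flat} and Proposition~\ref{prop:three}, $\D_\tau\le(\mathcal K\D)_\tau$ at $y$. Let $\sigma\le\tau$. By \eqref{eq:mom}, the process from $y$ satisfies $\psi(Z_\sigma)\ge\psi(y)/2$, except with probability at most $C\tau^2/\psi(y)^4\le CA^{-2}B_\tau(y)$. Hence
\[
P_\sigma B_{\theta\tau}(y)\le\big((4\theta)^p+CA^{-2}\big)B_\tau(y).
\]
For large $A$ it follows that $(\mathcal KB)_\tau\le B_\tau$ at $y$. Since $\D\le1$, the family $F_\tau=(\D_\tau-B_\tau)_+$ therefore satisfies $F\le\mathcal KF$ everywhere. It vanishes outside $B^*(x,2c)$, and for $\tau\ge4c^2/A$.

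Fix $t_2<t_1<T$. Let $\mu_s=\hat P_{t_1,s}\m_{t_1}$ and $\Phi(\tau)=\int_0^{t_2}\int F_\tau\d\mu_s\d s$. Since $\int P_\sigma F\d\mu_s=\int F\d\mu_{s-\sigma}$, we get
\begin{equation}\label{eq:Phi}
\Phi(\tau)\le16C_0\theta^{-1}\Phi(\theta\tau)+C_0\theta^2\Phi(\tau/\theta).
\end{equation}
On the other hand, \eqref{eq:avg} and (\emph{vol}) give
\[
\int_{s-\tau}^s\int\D_\tau\d\mu_{s'}\d s'\le Ce^{KT}\tau\int|\N_{2\tau}|\d\m_s .
\]
Integrating in $s$ and using (\emph{sub}), we find $\sup_\tau\tau^{-p}\Phi(\tau)<\infty$. By \eqref{eq:Phi} and the choice of $\theta$, this supremum is at most half of itself. So $\Phi=0$.

Thus $\int P_\sigma F_\tau\d\m_{t_1}=0$ for almost every $\sigma$. The integrand is continuous and $\m_{t_1}$ has full support. So $P_\sigma\D_\tau\le P_\sigma B_\tau$ on all of $X_{t_1}$ for these $\sigma$. Letting $\sigma\to0$ in Lemma~\ref{lem:base} gives $\D_{\tau/2}\le CB_\tau$ on $X_{t_1}$. The time $t_1$ was arbitrary, and the remaining values of $\tau$ are covered by \eqref{eq:tent}.
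\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}

Let $\eta$ be a small constant. By Proposition~\ref{prop:decay}, after a further rescaling by a fixed factor we may assume
\begin{equation}\label{eq:standing}
\N_2(y)\ge-\eta,\qquad\D_\tau(y)\le\eta\tau^p\qquad\text{for }y\in B^*(x,1),\ \tau\le2 .
\end{equation}
On $\R^n\times\R$ we use the parabolic norm $\|(\xi,t)\|=\max\{|\xi|,|t|^{1/2}\}$ and the corresponding H\"older spaces.

\emph{Step 1: a H\"older continuous metric.} Take an almost optimal heat flow at $(x,2)$ and truncate it at backward time $1$. Call the result $u$. By \eqref{eq:trunc} and \eqref{eq:lip}, we can arrange that $|u|\le C$ and that
\[
|\Cov_{1/2}u(y)-I|+e_u(y,\tfrac12)\le C(n)\eta\qquad\text{for all }y\in B^*(x,c).
\]
Iterate \eqref{eq:decay}, with a fixed $\theta$ such that $C\theta\le\theta^{3/4}/2$. By \eqref{eq:standing} we get $e_u(y,\tau)\le C(n)\eta\tau^{3/4}$ for $\tau\le\frac12$. These energies are summable over dyadic scales. So $\Cov_\tau u/2\tau$ stays close to $I$, which justifies the iteration.

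Put $G=\Gamma(u)$. Summing \eqref{eq:e} over dyadic scales gives, on $B^*(x,c)$,
\begin{equation}\label{eq:G}
|G-I|\le\tfrac12,\qquad|P_\tau G-G|\le C\tau^{3/4}\quad(\tau\le\tfrac14).
\end{equation}
Since $G$ is bounded on the whole slices, \eqref{eq:G} and \eqref{eq:lip} show that $G$ is H\"older continuous for $d^*$.

\emph{Step 2: the map $\Psi=(u,\ft)$ is bi-Lipschitz.} It is Lipschitz by \eqref{eq:lip}. We claim that, after decreasing $c$,
\begin{equation}\label{eq:bilip}
d^*(y,y')\le C_1\|\Psi(y)-\Psi(y')\|\qquad\text{on }B^*(x,c).
\end{equation}
Otherwise there is a sequence of flows and points with $0<d^*(y,y')\to0$ and $\|\Psi(y)-\Psi(y')\|=o(d^*(y,y'))$. Rescale so that $d^*(y,y')=1$. Measure backward time from the earlier of the two points, and call their kernels $\nu_\tau$ and $\nu_\tau'$.

By Step 1, the rescaled map $u$ gives a splitting sequence at both points, at every fixed scale and with asymptotically the same affine normalisation. So its laws under $\nu_2$ and $\nu_2'$ have the same Gaussian limit. Let $v_k$ be uniformly bounded heat flows starting at backward time $3$. By Lemma~\ref{lem:blow}, along a subsequence $v_k-v\circ u\to0$ in $\nu_2$-probability, for some bounded continuous $v$. By Lemma~\ref{lem:calc}(iv) the same holds for $\nu_2'$. So $v_k(y)-v_k(y')\to0$, which means that $\|\nu_3-\nu_3'\|_{TV}\to0$.

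We now use concavity for the mixture $\mu_\tau=\frac12(\nu_\tau+\nu_\tau')$. The Jensen--Shannon divergence
\[
j(\tau)=\tfrac12\ent(\nu_\tau)+\tfrac12\ent(\nu'_\tau)-\ent(\mu_\tau)
\]
satisfies $\frac12\|\nu_\tau-\nu_\tau'\|_{TV}^2\le j(\tau)\le\|\nu_\tau-\nu_\tau'\|_{TV}$. By \eqref{eq:standing}, the concave function $E(\tau)=(4\pi e)^{-1}\exp(-\frac2n\ent(\mu_\tau))$ obeys
\[
\tau e^{2(j(\tau)-\eta)/n}-o(1)\le E(\tau)\le\tau e^{2j(\tau)/n}+o(1).
\]
Hence $E(3)\le3+o(1)$ and $E(4)\ge4-C\eta$. Concavity gives $E(a)\le a+C\eta$ for $a<1$. So $j(a)\le C(n)\eta/a$.

Fix $a=a(H)$ small, and then $\eta$ so small that $\|\nu_a-\nu_a'\|_{TV}\le\frac12$. The two measures then have a common part of mass at least $\frac12$. By the variance bound, $W_1(\nu_a,\nu_a')\le5\sqrt{Ha}\le\frac12$. This contradicts $d^*(y,y')=1$ and proves \eqref{eq:bilip}.

\emph{Step 3: $\Psi$ is a chart.} Let $Q$ be the open cylinder of radius $c/2C_1$ about $\Psi(x)$, and put $U=B^*(x,c)\cap\Psi^{-1}(Q)$. Then $U\subset B^*(x,c/2)$ by \eqref{eq:bilip}. Let $t_1=\sup\ft(U)$ and $Q_-=Q\cap\{t<t_1\}$. By Lemma~\ref{lem:future}, $\Psi(U)\subset Q_-$.

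Let $y\in U$ and let $\sigma$ be small. The law of $(u(Z_\sigma)-u(y))/\sqrt\sigma$ is then close to a nondegenerate Gaussian, uniformly in $y$. So for every unit vector $e$ there is $y'$ at time $\ft(y)-\sigma$ with
\[
d^*(y,y')\le C\sqrt\sigma,\qquad|u(y')-u(y)-\sqrt\sigma e|\le\sqrt\sigma/10 .
\]
Many such steps steer $\Psi(y)$ towards any earlier point of $Q$. Hence $\Psi(U)$ is dense in every slice of $Q_-$.

By \eqref{eq:dstar}, $W_1(\nu_{y;s},\nu_{y';s})\le d^*(y,y')$ if $d^*(y,y')^2<\ft(y)-s$. Any two points of $\Psi(U)$ later than $s$ can be joined by a chain of such pairs. We take short spatial steps at the later time, followed by dyadic steps in time. Then \eqref{eq:bilip} gives
\begin{equation}\label{eq:chain}
W_1(\nu_{y;s},\nu_{y';s})\le C\|\Psi(y)-\Psi(y')\|\qquad\text{for }y,y'\in U\text{ later than }s .
\end{equation}

Let $(\xi,s)\in Q_-$, and let $\Psi(y)$ tend to $(\xi,s)$ from later times. By \eqref{eq:chain}, the variance bound and completeness, $\nu_{y;s}$ converges in $W_1$ to a Dirac mass $\delta_z$. Then $d^*(y,z)\to0$. So $z\in U$ and $\Psi(z)=(\xi,s)$. By Lemma~\ref{lem:future}, every $z\in U$ arises in this way. Hence $\Psi:U\to Q_-$ is a bijection, and it is bi-Lipschitz for each $d_s$. From now on we identify $U$ with $Q_-$.

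\emph{Step 4: the heat operator and the distance.} Put $L=G^{ij}\partial_i\partial_j-\partial_t$ and $g=G^{-1}$. Let $f$ be bounded and of class $C^{2,1}$ near $y\in U$. Taylor's formula and \eqref{eq:mom} give
\begin{equation}\label{eq:gen}
\big(P_\sigma f(y)-f(y)\big)/\sigma\to Lf(y)\qquad(\sigma\to0).
\end{equation}
So every heat flow $v$ is a viscosity solution of $Lv=0$. The coefficients are H\"older continuous. By comparison with the classical solution of the Dirichlet problem, $v$ is therefore classical. Applying \eqref{eq:gen} to $v^2$ gives $\Gamma(v)=|\nabla v|_g^2$.

The inequality $|\nabla(\xi\cdot u)|^2\le G(\xi,\xi)$ shows that the $g_s$-length of a curve is at most its $d_s$-length. Conversely, let $f$ be bounded and $1$-Lipschitz on $X_s$. Then $|\nabla P_{t,s}f|_g\le1$, and $P_{t,s}f\to f$ as $t\downarrow s$. So $f$ is locally $1$-Lipschitz for $g_s$. Thus $d_s$ is locally the distance of $g_s$.

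\emph{Step 5: the equation.} By \eqref{eq:G}, on every cylinder of radius $r$ the function $G$ is within $Cr^{3/2}$ of a solution of $Lv=0$. Affine functions of $\xi$ are solutions too. Let $\omega(r)$ be the error of the best such affine approximation of $G$ on the cylinder. Schauder estimates give $\omega(\theta r)\le C\theta^2\omega(r)+Cr^{3/2}$. Hence $G\in C^{3/2}$, and spatial gradients of heat flows belong to $C^{5/2}$.

Fix $y\in U$. Heat flows realise all spatial $2$-jets at $y$. Indeed, after blowing up, heat flows with compactly supported data converge in $C^2$ to the Euclidean ones. Choose an $\R^n$-valued heat flow $w$ whose Jacobian $J=\partial w$ equals $I$ at $y$, and whose $g$-Hessian vanishes at $y$. Then $\Gamma(w)=JGJ^T$ has zero spatial gradient at $y$. So $\|\Gamma(w)-G(y)\|_{3/2,\tau}=O(\tau^{3/4})$.

Apply \eqref{eq:korn} to $G(y)^{-1/2}w$, with $\delta=8^{-2}$. By \eqref{eq:standing}, its energy satisfies $e(\tau/8)\le O(\tau^p)+8^{-2}e(\tau)$ for small $\tau$. Hence $e_w(y,\tau)=O(\tau^p)$, and so
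\begin{equation}\label{eq:zero}
P_\tau\Gamma(w)(y)-\Gamma(w)(y)=O(\tau^p)=o(\tau).
\end{equation}

Let $\ell$ be the affine Taylor polynomial of $G$ at $y$. At parabolic distance $r$ from $y$ we have $JGJ^T=J\ell J^T+(G-\ell)+O(r^{5/2})$. So \eqref{eq:gen} and \eqref{eq:zero} yield
\[
\big(P_\tau G(y)-G(y)\big)/\tau\to-L(J\ell J^T)(y).
\]
At $y$, the derivatives $\partial J$ are the Christoffel symbols, and $L\partial_lw=-\partial_lG^{ij}\partial_i\partial_jw$. So the limit is a universal expression $\mathcal Q(G,\partial G)$, smooth in $G$ and quadratic in $\partial G$. As in Step 4, $G$ is then a classical solution of $LG=\mathcal Q(G,\partial G)$. By Schauder theory it is smooth, with uniform interior bounds up to time $t_1$.

Define $\partial_\ft=\partial_t+(\Delta_g\xi^i)\partial_i$, so that $L=\Delta_g-\partial_\ft$. For a scalar heat flow $v$, Bochner's formula reads
\[
L|\nabla v|^2=2|\nabla^2v|^2+(2\Ric+\mathcal L_{\partial_\ft}g)(\nabla v,\nabla v).
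\]
Take $v=\xi\cdot w$ and use \eqref{eq:zero}. This gives $\mathcal L_{\partial_\ft}g=-2\Ric$ at $y$.

\emph{Step 6: the measure.} Solving the Dirichlet problem on a subcylinder gives
\[
\nu_{y;s}=\nu^0_{y;s}+\int\nu_{y';s}\d\pi(y').
\]
Here $\nu^0$ is the Dirichlet heat kernel, and $\pi$ is the caloric measure on the lateral boundary. As $b=\ft(y)-s\to0$, the density of $\pi$ tends to zero exponentially, locally uniformly in $y$.

Let $A$ be a compact set of zero volume in the slice of the subcylinder at time $s$. By the decomposition and the variance bound, $P_{t,s}1_A\to0$ uniformly as $t\downarrow s$. So $P_{t,s}1_A=0$. By (\emph{vol}), $\hat P_{t,s}\m_t\to\m_s$ in total variation. Thus $\m_s\ll\vol$ on $U$. Conversely $\vol\ll\m_s$, because the entropies are finite. Write $\m_s=e^{-\phi_s}\vol$.

The boundary term contributes $o(1)$ to the entropy of $\nu_{y;s}$. The lower bound follows from the finiteness of $\m_s$. The upper bound follows from convexity and $\ent_s(\nu_{y';s})\le Y-\frac n2\log(\ft(y')-s)$. So the short-time asymptotics of $\nu^0$ give, locally uniformly,
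\begin{equation}\label{eq:phi}
\N_b(y)=-\int\phi_s\d\nu^0_{y;s}+o(1)\qquad(b\to0).
\end{equation}
It follows that $0\le\phi_s\le Y$. Then (\emph{sub}) gives $\phi_s=0$ for almost every $s$. Since $\N_b(y)$ is continuous in $b$, it tends to zero locally uniformly. Thus $U\subset\Reg$, and \eqref{eq:phi} gives $\phi_s=0$ for every $s$.

Finally, suppose that $Q_-\ne Q$. Small balls about the axis of $Q$ have measure bounded below as $s\uparrow t_1$. So Lemma~\ref{lem:future} produces points of $U$ later than $t_1$, which is impossible. Hence $Q_-=Q$. Halving the radius of $Q$ and decreasing $\eps$ completes the proof.\qed

\subsection{The singular set}\label{sec:sing}

Work on a compact subinterval of $(0,T)$ and fix a small $r_0$. Let $\rho_0(x)$ be the supremum of all $r\le r_0$ with $\N_{r^2}(x)\ge-\eps$, or zero if there is none. The \emph{regularity scale} is
\[
\rho(x)=\sup_{x'}\big(\tfrac\eps2\rho_0(x')-d^*(x,x')\big)_+ .
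\]
It is $1$-Lipschitz, and $\Reg=\{\rho>0\}$. By Theorem~\ref{thm:reg}, the flow has bounded geometry at scale $\rho(x)$ around $x$, forwards and backwards in time. Moreover,
\begin{equation}\label{eq:rho}
\N_\tau(x)<-\eps\qquad\text{whenever }(2\rho(x)/\eps)^2<\tau\le r_0^2 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:partial}]
The charts of Theorem~\ref{thm:reg} are compatible, because their components are heat flows. So $\X$ is a smooth Ricci flow on the open set $\Reg$. Part (iii) follows from \eqref{eq:rho}, (\emph{sub}) and Markov's inequality.

A partition of unity gives smooth functions $0\le\eta_r\le1$ which vanish on $\{\rho\le r\}$, equal $1$ on $\{\rho\ge2r\}$, and satisfy $|\Box\eta_r|+|\nabla\eta_r|^2\le Cr^{-2}$. Let $\mu_s=\hat P_{t,s}\mu$, where $\mu$ has a bounded density with compact support in $\Reg\cap X_t$. By (\emph{vol}) and (iii),
\[
\iint\big(|\Box\eta_r|+|\nabla\eta_r|^2\big)\d\mu_s\d s=O(r^{2p-2})\to0 .
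\]
By \eqref{eq:gen}, $\frac{\mathrm d}{\mathrm ds}\int\eta_r\d\mu_s=\int\Box\eta_r\d\mu_s$. So $\mu_s$ is concentrated on $\Reg$ for every $s$. For almost every $t$ the measure $\m_t$ is concentrated on $\Reg$, and then so is $\hat P_{t,s}\m_t$. Letting $t\downarrow s$ proves (ii).

Let $w\ge0$ be smooth on $\Reg$ with $\Box w\ge0$, and put $\beta(w)=kw/(k+w)$. Since $(\beta')^2\le k|\beta''|$,
\[
\Box\big(\eta_r^2\beta(w)\big)\ge\eta_r^2\beta'(w)\Box w-Ck\big(|\Box\eta_r|+|\nabla\eta_r|^2\big).
\]
Integrate against $\mu_s$. Let $r\to0$, then let $\mu$ tend to a Dirac mass, and then let $k\to\infty$. This gives
\begin{equation}\label{eq:minprinc}
w\ge P_\tau w+\int_0^\tau P_\sigma\Box w\d\sigma\qquad\text{on }\Reg .
\end{equation}
So $P_{t,s}f$ is the minimal nonnegative solution with datum $f\ge0$. This proves (i).

For (iv), let $x\in X_t$ with $\rho(x)\le r$, and let $t-2r^2\le s\le t-r^2$. By \eqref{eq:mom}, the set $A=X_s\cap\{\rho\le C_\delta r\}$ satisfies $\nu_{x;s}(A)\ge1-\delta$. If $\m_s(A)\le1$, Jensen's inequality gives
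\[
(1-\delta)\log(1/\m_s(A))-C\le\ent_s(\nu_{x;s})\le Y-n\log r .
\]
So $\m_s(A)\ge cr^{n/(1-\delta)}$. By (iii), the closure of $\ft(\{\rho\le r\})$ has measure $O(r^{2p-n/(1-\delta)})$. For small $\delta$ this tends to zero. Outside the intersection of these closures, $\rho$ is bounded below locally in time. The slices there have finite volume, so they are closed manifolds.
\end{proof}

Differentiating (\emph{vol}) at $t=s$ shows that $R\ge-K$ on $\Reg$. Since $\Box R=2|\Ric|^2$, inequality \eqref{eq:minprinc} gives
\begin{equation}\label{eq:R}
R\ge P_\tau R+2\int_0^\tau P_\sigma|\Ric|^2\d\sigma .
\end{equation}

\section{Uniqueness in dimension three}\label{sec:unique}

Let $\X$ be as in Theorem~\ref{thm:3d}(ii). We fix $T'<T$ and consider times in $[t_0/2,T']$. Constants may depend on $\X$ and $T'$. We call the times provided by Corollary~\ref{cor:partial}(iv) \emph{smooth}.

At a smooth time $t$, let $\mu=\xi^2\vol$ be a probability measure with smooth positive density. The time derivative of the entropy along the conjugate heat flow is Perelman's $\F=\int(4|\nabla\xi|^2+R\xi^2)\d\vol$. So the concave function $E(s)=\exp(-\frac23\ent_s(\hat P_{t,s}\mu))$ satisfies
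\[
E(t/2)\le E(t)(1+t\F/3).
\]
Moreover $E(t/2)\ge c$, by $\N\ge-Y$ and convexity of the entropy. Hence $\int\xi^2\log\xi^2\le\frac32\log(C(\F+K+1))$. By the truncation argument of \cite{BCLS}, this implies the Sobolev inequality
\begin{equation}\label{eq:sob}
\|\xi\|_{L^6}^2\le C\int\big(8|\nabla\xi|^2+(R+K+1)\xi^2\big)\d\vol\qquad\text{for all }\xi\in C^\infty(X_t).
\end{equation}

\subsection{Scales of almost constant entropy}

\begin{lemma}\label{lem:pinch}
Consider points $z_k$, and rescale $\X$ by factors tending to infinity. Suppose that, in the rescaled flows, $\N_1(z_k)\le-\eps$ and $\N_1(z_k)-\N_4(z_k)\to0$. Then there are $\tau_k\in[1,2]$ such that $P_{\tau_k}1_{\{R\ge1/4\}}(z_k)\to1$.
\end{lemma}

\begin{proof}
At a smooth time, the kernel of $z_k$ is carried by one closed component. Write it as $\nu=e^{-f}\vol$, and put $S=\Ric+\nabla^2f-g/2\tau$. The function $\tau\N_\tau$ is concave, and at smooth times its second derivative is $-2\tau\int|S|^2\d\nu$ by Perelman's formula \cite{P02}. So the hypothesis gives $\int_1^2\int|S|^2\d\nu\d\tau\to0$.

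Monotonicity of $\N$ gives $P_aR(z_k)\le\F\le3/2a$ at smooth times. Together with \eqref{eq:R} and $R\ge-o(1)$, this bounds $\int_1^2P_\tau|\Ric|^2(z_k)\d\tau$. In dimension three, $|\Rm|\le C|\Ric|$. So there are smooth times $\tau_k\in[1,2]$ at which
\begin{equation}\label{eq:L2}
\int|S|^2\d\nu\to0,\qquad\int\big(|\Rm|^2+|\nabla^2f|^2+|\nabla f|^4\big)\d\nu\le C .
\end{equation}
The last term is bounded because $\int|\nabla f|^4\d\nu=\int\operatorname{div}(|\nabla f|^2\nabla f)\d\nu$. We may pass to subsequences and assume $\tau_k\to\tau$.

Put $\tilde g=(1+e^f)^2g$. By \eqref{eq:L2} and the formula for conformal changes,
\[
\int\big(|\widetilde{\Rm}|_{\tilde g}^2+|\mathrm df|_{\tilde g}^4\big)\d\vol_{\tilde g}\le C\int\frac{|\Rm|^2+|\nabla^2f|^2+|\nabla f|^4}{1+e^f}\d\vol_g\le C .
\]
The form $\int(8|\nabla\xi|^2+R\xi^2)$ is conformally covariant, and $\tilde g\ge g$. So $\tilde g$ also satisfies \eqref{eq:sob}. On sets of small volume, H\"older's inequality absorbs the zeroth order terms. Hence all $\tilde g$-balls of radius $r\le1$ have volume at least $cr^3$.

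An $L^q$ curvature bound with $q>n/2$ and such a volume bound give a uniform lower bound on the $W^{2,q}$ harmonic radius \cite{And90,Pet97}. By Morrey's inequality, $f$ is then uniformly H\"older continuous for $\tilde g$. Since $\int e^{-f}\d\vol_g=1$, it follows that $f\ge-C$. Since $\N\le0$, we have $\int f\d\nu\le C$. So we can choose base points with $f\le C$.

The pairs $(\tilde g,f)$ subconverge, weakly in $W^{2,2}_{\rm loc}$, to a pair on a complete pointed manifold. The metrics $g$ converge too. The Bianchi identity gives
\[
\nabla\big(R+2\Delta f-|\nabla f|^2+f/\tau_k\big)=2\operatorname{div}S-2S(\nabla f)\to0\quad\text{in }W^{-1,2}_{\rm loc}.
\]
Together with $\tr S\to0$, this shows that $R$ converges strongly in $L^2_{\rm loc}$. The limit satisfies $S=0$ and $R\ge0$, and $R+|\nabla f|^2-f/\tau$ is constant. By elliptic regularity it is smooth. Since $|\nabla f|^2\le f/\tau+C$, the function $f$ is bounded along curves of finite $g$-length. So $g$ is complete, because $\tilde g$ is.

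The limit measure $e^{-f}\vol$ has some mass $m\in(0,1]$. Apply the Poincar\'e inequality in (\emph{super}) to cut-off functions with small gradient. This gives $m(1-m)=0$, so $m=1$.

A complete three-dimensional gradient shrinking soliton is the Gaussian soliton, or a quotient of the round $S^3$ or $S^2\times\R$ \cite{CCZ08}. In the Gaussian case, Fatou's lemma applied to $(f+C)e^{-f}$ gives $\liminf\N_{\tau_k}(z_k)\ge0$, contrary to the hypothesis. In the other cases $R\ge1/\tau\ge\frac12$ everywhere.
\end{proof}

\begin{lemma}\label{lem:curv}
Where $\rho$ is small, $c\le R\rho^2\le C$. Moreover $\Rm\ge-o(R)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The upper bound follows from Theorem~\ref{thm:reg}. For the lower bound, rescale so that $\rho(x)=1$. By \eqref{eq:rho}, $\N_\tau(x)\le-\eps$ for $\tau\ge C$. Since $\N$ is monotone and bounded, for every $\delta$ there is $\tau\in[C,C_\delta]$ with $\N_\tau(x)-\N_{4\tau}(x)\le\delta$. Fix a small $\delta$. If the original $\rho(x)$ is small, Lemma~\ref{lem:pinch} and \eqref{eq:R} give $R(x)\ge1/8\tau\ge c$.

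For the second claim we follow White's argument for mean convex flows \cite{Whi03}. Let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of the curvature operator, normalised to have sum $R$. Suppose that $\liminf_{R\to\infty}\lambda_1/R=-a<0$. By the first claim, $a$ is finite. A blow-up at the regularity scale gives a local smooth flow with $\lambda_1+aR\ge0$, and with equality at a point where $R>0$. At that point, the reaction term in Hamilton's equation for $\lambda_1+aR$ equals
\[
R^{-1}\big[\lambda_2^2(\lambda_3-\lambda_1)+\lambda_3^2(\lambda_2-\lambda_1)\big].
\]
This is positive because $\lambda_1<0<\lambda_3$, which contradicts the maximum principle.
\end{proof}

\subsection{Canonical neighbourhoods}

We write $x'\in P(x,r)$ if
\[
0\le\ft(x)-\ft(x')\le r^2\quad\text{and}\quad W_1(\nu_{x;\ft(x')},\delta_{x'})\le r .
\]

\begin{lemma}\label{lem:chain}
Let $A<\infty$. There is no infinite sequence $x_j\in\Reg$ with $x_{j+1}\in P(x_j,A\rho(x_j))$ and $\rho(x_{j+1})\le\rho(x_j)/2$ for all $j$.
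\end{lemma}

\begin{proof}
Suppose there is one, and put $\rho_j=\rho(x_j)$. By the contraction of $W_1$, we have $x_l\in P(x_j,2A\rho_j)$ for all $l>j$.

Given $k$, the intervals $[\rho_j^2/k,k\rho_j^2]$ overlap at most $C\log k$ times. Take $l$ large and $z=x_l$. Then there is $j\in[l/3,2l/3]$ such that $\N_\tau(z)$ varies by at most $1/k$ on the $j$-th interval. By \eqref{eq:rho}, it is at most $-\eps$ there. Rescale so that $\rho_j=1$, and let $k\to\infty$.

Fix $\sigma>0$. Lemma~\ref{lem:pinch} gives times $s\in[\ft(z)-2\sigma,\ft(z)-\sigma]$ with $\nu_{z;s}(R\ge1/4\sigma)\to1$. By Lemma~\ref{lem:calc}(iv), the same holds for $\nu_{x_j;s}$. So \eqref{eq:R} gives $\liminf R(x_j)\ge1/4\sigma$. For small $\sigma$ this contradicts $R\rho^2\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}(ii)]
Let $\tilde\Reg$ be the orientation double cover of $X_0\cup\Reg$ over $[0,T']$. By Lemma~\ref{lem:curv}, a curvature bound at a point gives a lower bound on $\rho$ at the corresponding scale. So $\tilde\Reg$ is $0$-complete and non-collapsed. At high curvature it satisfies $|\nabla R^{-1/2}|+|\partial_\ft R^{-1}|\le C$ and $\Rm\ge-o(R)$.

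Fix a small $\delta\le\delta_0$, and call a point \emph{good} if its lifts are $\delta$-canonical. We use the compactness part of the proof of Perelman's canonical neighbourhood theorem \cite[12.1]{P02}; see \cite[Section 52, Steps 2--4]{KL08}. Under the properties just listed, it says the following. Suppose that $R(x_k)\to\infty$, and that all points of $P(x_k,k\rho(x_k))$ with $\rho\le\rho(x_k)/2$ are good. Then the flows based at lifts of $x_k$ and rescaled by $R(x_k)$ subconverge to a $\kappa$-solution.

Let us check that this hypothesis covers the points used in that argument. It needs canonical neighbourhoods only at points $x'$ whose curvature exceeds a fixed multiple of $R(x_k)$. After rescaling, these points lie within bounded time of $x_k$, and within bounded distance of its trajectory, along which the curvature is bounded down to time $\ft(x')$. Apply \eqref{eq:chain} along this trajectory, and use Lemma~\ref{lem:curv}. It follows that $x'\in P(x_k,k\rho(x_k))$ and $\rho(x')\le\rho(x_k)/2$ for large $k$.

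Consequently there are $A$ and $r_1$ with the following property. If $x$ is not good and $\rho(x)\le r_1$, then $P(x,A\rho(x))$ contains a point $x'$ which is not good and has $\rho(x')\le\rho(x)/2$. For small $r_1$ all these points are later than $t_0$. Iterating would contradict Lemma~\ref{lem:chain}. So all points of large curvature are good.

By Theorems~\ref{thm:KL} and~\ref{thm:BK}, $\tilde\Reg$ is isomorphic to two copies of $\M_{[0,T']}$. The deck transformation exchanges the two initial slices. By uniqueness of the extension, it exchanges the two copies. So $X_0\cup\Reg$ is isomorphic to $\M$ over $[0,T']$. These isomorphisms are compatible as $T'\uparrow T$.
\end{proof}

\section{Existence in dimension three}\label{sec:exist}

Heat kernels on singular Ricci flows have been studied in \cite{Lai21,Bam23,YLi}, and several of the properties below can be found there. We verify Definition~\ref{def:main} directly from Theorem~\ref{thm:KL}.

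\begin{proof}[Proof of Theorem~\ref{thm:3d}(i)]
Let $\nu$ be the minimal heat kernel of $\M$. We have $\Box R\ge\frac23R^2$ and $|\nabla R|^2\le C\bar R^3$. So for small $\delta$, the function $\bar R^{1+\delta}+C\ft$ is a proper supersolution. Using it as a barrier, we see that the measures $\nu_{x;s}$ have mass one, and that
\begin{equation}\label{eq:mp}
\Box w\le0,\quad|w|\le C\bar R\qquad\Longrightarrow\qquad w_t\le P_{t,s}w_s .
\end{equation}
Let $\eta_k=\zeta(\bar R/k)$ for a fixed cut-off function $\zeta$. Then $|\Box\eta_k|+|\nabla\eta_k|^2\le C\bar R1_{\{\bar R\ge k\}}$, which tends to zero in $L^1$ of space-time. Testing the heat equation with $\eta_k$ and using $R\ge-K$ gives the inequality in (\emph{vol}). Continuity of the volume is part of Theorem~\ref{thm:KL}.

\emph{Condition (super).} Let $f\in C_c^\infty(\M_s)$ and $u=P_{\cdot,s}f$. Local estimates give $|\nabla u|^2+|\Delta u|\le C\bar R$. Since $\Box|\nabla u|\le0$, we get $|\nabla u|\le P_{t,s}|\nabla f|$ from \eqref{eq:mp}. This extends to bounded Lipschitz $f$, because $P_{t,s}|\nabla\eta_k|\to0$. The identity
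\[
P_{t,s}f^2-u_t^2=2\int_s^tP_{t,r}|\nabla u_r|^2\d r
\]
then gives both variance inequalities. By \eqref{eq:lip}, the kernels and these inequalities extend to the completions $X_t$.

For the concentration bound, put $F=(P_{t,s}\otimes P_{t,s})\min\{d_s,L\}^2$ and $D(x)=F(x,x)$. The gradient estimate in $y$ and the lower variance inequality in $x$ give $|\nabla_x\nabla_yF|\le C\sqrt{F/(t-s)}$. Hence $\Box D\le C\sqrt{D/(t-s)}$. Since $D$ is bounded and vanishes at time $s$, \eqref{eq:mp} gives $D\le H(t-s)$ with a universal $H$. Now let $L\to\infty$.

\emph{Condition (ent).} For any $t_*\in\R$, put $\tau=t_*-\ft$ and
\[
V=\tau^2R+2\tau\Delta u-|\nabla u|^2-\tfrac32\tau .
\]
Then $\Box V=2|\tau\Ric+\nabla^2u-g/2|^2\ge0$. So $V_t\ge P_{t,s}V_s$ by \eqref{eq:mp}.

Let $\mu_t=\varrho_t\vol$ be the conjugate heat flow from a smooth compactly supported probability density at time $t_1$. Put $\F_t=\int(R+|\nabla\log\varrho|^2)\d\mu_t$. On a compact slice, $\int V\d\mu\le\tau^2\F-\frac32\tau$, with equality if $u=-\tau\log\varrho$. Choose $f$ in this way at time $s$. It follows that $\tau^2\F_t-\frac32\tau$ is nondecreasing on the full-measure set of times with compact slices. Optimising over $t_*$ gives $\F'\ge\frac23\F^2$ in the sense of distributions.

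Since $\varrho$ is bounded, testing with $\eta_k$ shows that $\ent_t(\mu_t)$ is a primitive of $\F$. So $E(t)=\exp(-\frac23\ent_t(\mu_t))$ is concave. Since $E>0$, this gives $\F_0\le3/2t_1$. The Sobolev inequality of $(M,g)$ then gives $E(0)\ge ct_1$. By concavity, $E(t)\ge c(t_1-t)$.

As in Section~\ref{sec:unique}, inequality \eqref{eq:sob} follows at almost every time. Davies's argument, as in \cite{Zha07}, then bounds the density of $\nu_{x;s}$ by $C(t-s)^{-3/2}$. So the entropies converge when an arbitrary $\mu\in\mathcal P(X_{t_1})$ is approximated by smooth densities. This proves concavity in general, and also $\N\ge-Y$.

At $x\in\M$, the local expansion of the heat kernel along a Ricci flow gives $\N_\tau(x)\to0$ and $\N_\tau(x)\ge-C\tau^2\bar R(x)^2$. Here the density bound controls the contribution from outside the neighbourhood of bounded geometry. By monotonicity $\N\le0$ on $\M$, and by continuity on the completions.

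\emph{Condition (sub).} We have shown that $|\N_\tau|\le C\min\{1,\tau^2\bar R^2\}\le C\tau^p\bar R^p$. It remains to prove that $\bar R^{1+q}$ is integrable over space-time for $q<1$; compare \cite{KL20}. A computation gives
\begin{equation}\label{eq:Rq}
q(\partial_\ft-R)R^q-\Delta R^q=-qR^{q-1}\Big[\big(R^2-2|\Ric|^2\big)+(1-q)\Big(\partial_\ft R-\frac{|\nabla R|^2}R\Big)\Big].
\end{equation}

Consider a three-dimensional $\kappa$-solution. The first term in the bracket equals $\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3\ge0$. The second is nonnegative, by Hamilton's trace Harnack inequality \cite{Ham93} and $\Ric\le\frac12Rg$. If the first term vanishes somewhere, the solution is a quotient of the round cylinder, and then the second equals $(1-q)R^2$. By the compactness of $\kappa$-solutions \cite{P02}, the bracket is therefore at least $c(1-q)R^2$.

Put $\Phi=\bar R^q(1+\bar R/l)^{-\delta}$. By \eqref{eq:Rq} and Theorem~\ref{thm:KL}(ii),
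\[
q(\partial_\ft-R)\Phi-\Delta\Phi\le-\big(cq(1-q)-C\delta\big)\bar R\Phi
\]
outside a compact set which does not depend on $l$. Suppose that $C\delta<cq(1-q)$ and that $\bar R^{1+q-\delta}$ is integrable. Test the inequality with $\eta_k$, let $k\to\infty$, and then let $l\to\infty$. This shows that $\bar R^{1+q}$ is integrable.

To start the induction, take $\delta=q$ small and use instead $(\partial_\ft-R)\Phi\le-\frac12\bar R\Phi$. This holds at high curvature because $|\partial_\ft R|\le C\bar R^2$. Since $\bar R$ is integrable, finitely many steps reach any $q<1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And90} M.~T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, \emph{Invent. Math.} 102 (1990).

\bibitem{AK22} S.~Angenent and D.~Knopf, Ricci solitons, conical singularities, and nonuniqueness, \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{BCLS} D.~Bakry, T.~Coulhon, M.~Ledoux and L.~Saloff-Coste, Sobolev inequalities in disguise, \emph{Indiana Univ. Math. J.} 44 (1995).

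\bibitem{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{Bam20a} R.~H. Bamler, Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.

\bibitem{Bam23} R.~H. Bamler, Compactness theory of the space of super Ricci flows, \emph{Invent. Math.} 233 (2023).

\bibitem{Bam20b} R.~H. Bamler, Structure theory of non-collapsed limits of Ricci flows, arXiv:2009.03243.

\bibitem{BK22} R.~H. Bamler and B.~Kleiner, Uniqueness and stability of Ricci flow through singularities, \emph{Acta Math.} 228 (2022).

\bibitem{Bra78} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{CCZ08} H.-D. Cao, B.-L. Chen and X.-P. Zhu, Recent developments on Hamilton's Ricci flow, \emph{Surveys in Differential Geometry} 12 (2008).

\bibitem{CJN21} J.~Cheeger, W.~Jiang and A.~Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, \emph{Ann. of Math.} 193 (2021).

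\bibitem{CH} B.~Choi and R.~Haslhofer, Ricci limit flows and weak solutions, arXiv:2108.02944.

\bibitem{Cos85} M.~H.~M. Costa, A new entropy power inequality, \emph{IEEE Trans. Inform. Theory} 31 (1985).

\bibitem{Survey} M.~Erbar, M.~Flaim, E.~Hupp, Z.~Li, T.~Schultz and K.-T. Sturm, Synthetic approaches to Ricci flows, arXiv:2511.11477.

\bibitem{ELS} M.~Erbar, Z.~Li and T.~Schultz, Synthetic notions of Ricci flow for metric measure spaces, arXiv:2501.07175.

\bibitem{ES21} M.~Erbar and K.-T. Sturm, Rigidity of cones with bounded Ricci curvature, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{FHS} M.~Flaim, E.~Hupp and K.-T. Sturm, Gaussian volume functional, integral scalar curvature, and minimal super-Ricci flows, arXiv:2603.18942.

\bibitem{Ham93} R.~S. Hamilton, The Harnack estimate for the Ricci flow, \emph{J. Differential Geom.} 37 (1993).

\bibitem{HN18} R.~Haslhofer and A.~Naber, Characterizations of the Ricci flow, \emph{J. Eur. Math. Soc.} 20 (2018).

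\bibitem{HN14} H.-J. Hein and A.~Naber, New logarithmic Sobolev inequalities and an $\eps$-regularity theorem for the Ricci flow, \emph{Comm. Pure Appl. Math.} 67 (2014).

\bibitem{KL08} B.~Kleiner and J.~Lott, Notes on Perelman's papers, \emph{Geom. Topol.} 12 (2008).

\bibitem{KL17} B.~Kleiner and J.~Lott, Singular Ricci flows I, \emph{Acta Math.} 219 (2017).

\bibitem{KL20} B.~Kleiner and J.~Lott, Singular Ricci flows II, in \emph{Geometric Analysis}, Progr. Math. 333, Birkh\"auser, 2020.

\bibitem{KS18} E.~Kopfer and K.-T. Sturm, Heat flow on time-dependent metric measure spaces and super-Ricci flows, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{KS21} E.~Kopfer and K.-T. Sturm, Functional inequalities for the heat flow on time-dependent metric measure spaces, \emph{J. London Math. Soc.} 104 (2021).

\bibitem{Lai21} Y.~Lai, Producing 3D Ricci flows with nonnegative Ricci curvature via singular Ricci flows, \emph{Geom. Topol.} 25 (2021).

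\bibitem{Lak} S.~Lakzian, On weak formulations of (super) Ricci flows, arXiv:2604.10007.

\bibitem{LL} S.~Li and X.-D. Li, On the Shannon entropy power on Riemannian manifolds and Ricci flow, arXiv:2001.00410.

\bibitem{YLi} Y.~Li, Gromov--Hausdorff convergence of time-slices of singular Ricci flows in dimension three, arXiv:2606.13301.

\bibitem{ZLi} Z.~Li, Entropic Ricci bounds at conic singularities and boundaries, arXiv:2611.15796.

\bibitem{MT10} R.~J. McCann and P.~M. Topping, Ricci flow, entropy and optimal transportation, \emph{Amer. J. Math.} 132 (2010).

\bibitem{Non} \emph{Nonuniqueness of four-dimensional Ricci flow through a quotient neckpinch}, preprint, arXiv:2612.36462.

\bibitem{P02} G.~Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem{P03} G.~Perelman, Ricci flow with surgery on three-manifolds, arXiv:math/0303109.

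\bibitem{Pet97} P.~Petersen, Convergence theorems in Riemannian geometry, in \emph{Comparison Geometry}, MSRI Publ. 30, 1997.

\bibitem{Stu18} K.-T. Sturm, Super-Ricci flows for metric measure spaces, \emph{J. Funct. Anal.} 275 (2018).

\bibitem{Whi03} B.~White, The nature of singularities in mean curvature flow of mean-convex sets, \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem{Zha07} Q.~S. Zhang, A uniform Sobolev inequality under Ricci flow, \emph{Int. Math. Res. Not.} (2007).

\end{thebibliography}

\end{document}
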